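\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
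\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Polynomial growth and Gromov's theorem\\ for rigid $C^*$-tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Gromov's polynomial growth theorem from groups to rigid $C^*$-tensor categories. Up to Morita equivalence and finite index, a finitely generated category of polynomial growth is the product of the representation category of a compact Lie group and a nilpotent group twisted by a 3-cocycle. The proof uses an entropy estimate for the multi-matrix inclusions of a generating object. It follows that the growth exponent is an integer and that subfactors of polynomial growth have algebraic integer minimal index. For quantum groups of Kac type, we answer the question of Banica and Vergnioux on growth and return probabilities.
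\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Gromov \cite{Gro} proved in 1981 that a finitely generated group of polynomial growth has a nilpotent subgroup of finite index. Analytic proofs were later found by Kleiner \cite{Kle} and by Ozawa \cite{Oza}, the latter following an approach proposed by Shalom \cite{Sha}.

Growth is defined equally well for subfactors and for discrete quantum groups, where a rigid $C^*$-tensor category takes the place of the group. It appears in the work of Popa \cite{Pop} and of Hiai and Izumi \cite{HI} as a sufficient condition for strong amenability. Banica and Vergnioux \cite{BV} asked for the quantum analogue of a consequence of Gromov's theorem: do balls grow like $n^D$ exactly when return probabilities decay like $n^{-D/2}$? They verified this for duals of simply connected compact Lie groups. D'Andrea, Pinzari and Rossi \cite{DPR} related polynomial growth to topological dimension and to $*$-regularity. To our knowledge, no structure theorem has been available, even for compact quantum groups of Kac type.

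There are three evident sources of polynomial growth: fusion categories, nilpotent groups and compact Lie groups. We show that there are no others. \emph{A finitely generated rigid $C^*$-tensor category with simple unit has polynomial growth if and only if some Morita equivalent category has a subcategory of finite index of the form
$$\Rep(G)\boxtimes\Hilb_\Gamma^\omega,$$
with $G$ a connected compact Lie group with trivial center and $\Gamma$ a finitely generated torsion-free nilpotent group} (Theorem \ref{thm:main}).

Our entropy estimate is related to an idea of Giorgetti and Longo \cite{GL}. They study an inclusion with non-trivial centers by comparing two states on its relative commutant, and they express the comparison through the Perron-Frobenius theory of the matrix dimension. For a multi-matrix inclusion, the Markov trace restricts to their spherical state exactly when the sizes of the matrix blocks form a Perron-Frobenius eigenvector. They call such inclusions super-extremal. The inclusions given by the tensor powers of a generator of an infinite category only approach this situation. We use the rate at which they do so.

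In Section \ref{sec:growth}, we state the main theorem and collect the elementary properties of growth.

In Section \ref{sec:defect}, we compute the density between two natural states on the relative commutant. Its relative entropy is the entropy increment of the random walk on simple objects, so under polynomial growth it is $O(1/n)$ along a subsequence (Proposition \ref{prop:defect}).

In Section \ref{sec:cocycles}, we deduce that an infinite category of polynomial growth has first cohomology with values in a finite-dimensional object of its Drinfeld center (Theorem \ref{thm:HFD}). The plan of this section, which combines harmonic cocycles, entropy and the mean ergodic theorem, is Ozawa's \cite{Oza}.

In Section \ref{sec:lie}, we meet a phenomenon with no counterpart for groups. The central objects carrying cohomology obey permutation statistics, so they define a compact Lie group. When this group is connected, each of them is either trivial as an object or a semisimple Lie algebra (Proposition \ref{prop:lie}). In the second case the cocycle splits off a factor $\Rep(G)$ (Proposition \ref{prop:split}).

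In Section \ref{sec:proof}, we prove the main theorem. Gromov's theorem for groups is used there as an ingredient.

In Section \ref{sec:cons}, we draw the consequences for the minimal index (Corollary \ref{cor:index}) and for the question of Banica and Vergnioux (Corollary \ref{cor:BV}).

Growth is measured throughout with the intrinsic dimension. Quantum groups such as $SU_q(2)$, which grow polynomially only with respect to the ordinary dimension, are therefore not covered. It would be interesting to have a similar theorem for them.

\section{Growth, finite index and gradings}\label{sec:growth}

By a \emph{tensor category} we mean a small strict rigid $C^*$-tensor category with simple unit $I$, finite direct sums and subobjects. Subcategories are full and closed under all these operations. We write $XY$ for $X\otimes Y$, and $Y\prec X$ if $Y$ is a subobject of $X$. The set of classes of simple objects is $\Irr(\C)$.

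We use the dimension theory of \cite{LR}. Thus $r_X:I\to\ol XX$ and $\bar r_X:I\to X\ol X$ form a standard solution of the conjugate equations, and $d(X)$ is the intrinsic dimension. The standard trace $\Tr$ has $\Tr(1_X)=d(X)$, and $\tr$ is its normalization. We put $\|t\|_2^2=\tr(t^*t)$. The normalized right partial trace is
$$\psi_X(t)=d(X)^{-1}(1\otimes\bar r_X^*)(t\otimes 1_{\ol X})(1\otimes\bar r_X),\qquad t\in\Hom(YX,ZX).$$
By sphericality, Frobenius reciprocity is isometric for the inner products $\Tr(s^*t)$.

\begin{definition}
The \textbf{volume} of an object $X$ is
$$|X|=\sum_{Y\in\Irr(\C),\ Y\prec X}d(Y)^2 .$$
A \textbf{generator} is a self-conjugate object $X\succ I$ such that every simple object is contained in a power of $X$. We call $\C$ \textbf{finitely generated} if it has a generator. It has \textbf{polynomial growth} of degree at most $D$ if $|X^n|=O(n^D)$ for a generator $X$, hence for every object.
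\end{definition}

Two tensor categories are \emph{Morita equivalent} if they are the corners $\B_{11}$, $\B_{22}$ of a rigid 2-$C^*$-category with $\B_{12}\neq0$. Equivalently, the second is the category ${}_A\C_A$ of bimodules over a Q-system $A$ in the first, with $\Hom(I,A)=\CC$ \cite{Mue03}.

\begin{definition}
A subcategory $\D\subset\C$ has \textbf{finite index} if there is $R\in\C$ such that every simple object of $\C$ is contained in $RY$ for some $Y\in\D$. We say that $\C$ is \textbf{virtually} $\D$ if $\D$ is unitarily equivalent to a subcategory of finite index in a category Morita equivalent to $\C$.
\end{definition}

Let $\Hilb_\Gamma^\omega$ be the category of finite-dimensional $\Gamma$-graded Hilbert spaces with associator $\omega\in Z^3(\Gamma,\mathbb T)$.

\begin{theorem}\label{thm:main}
For a finitely generated tensor category $\C$, the following are equivalent:
\begin{itemize}
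\item[$(a)$] $\C$ has polynomial growth.
\item[$(b)$] $\C$ is virtually $\Rep(G)\boxtimes\Hilb_\Gamma^\omega$, where $G$ is a connected compact Lie group with trivial center and $\Gamma$ is a finitely generated torsion-free nilpotent group.
\end{itemize}
In this case $|X^n|\asymp n^{\dim G+D(\Gamma)}$ for every generator $X$, where the integer $D(\Gamma)$ is the growth degree of $\Gamma$.
\end{theorem}

\begin{remark}
Either group may be trivial. Morita equivalence cannot be omitted. Indeed every subcategory of finite index in $\Rep(O(2))$ is again equivalent to $\Rep(O(2))$, whereas $\Rep(O(2))$ is Morita equivalent to $\Hilb_{\ZZ\rtimes\ZZ_2}$.
\end{remark}

The theorem is proved in Section \ref{sec:proof}. We begin with three elementary lemmas.

\begin{lemma}\label{lem:volume}
\begin{itemize}
\item[$(i)$] If $W\neq0$ then $|Z|\leq|ZW|\leq d(W)^2|Z|$, and likewise for $WZ$. This also holds for 1-arrows in a rigid 2-$C^*$-category with simple units.
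\item[$(ii)$] Finite generation is Morita invariant. If $\C$ is virtually $\D$, and $X$, $Y$ are generators of $\C$, $\D$, then $|X^n|\leq c\,|Y^{cn}|$ and $|Y^n|\leq c\,|X^{cn}|$ for some integer $c$.
\item[$(iii)$] The relation ``is virtually'' is transitive.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ For simple $Y$ we have $|YW|\leq d(Y)^2d(W)^2$, which gives the upper bound. For the lower bound, Frobenius reciprocity gives
$$d(W)|Z|=\sum_{Y\prec Z}\sum_{U\prec ZW}d(Y)\dim\Hom(Y,U\ol W)\,d(U)\leq d(W)|ZW|.$$

$(ii)$ Let $0\neq M\in\B_{12}$ and let $X$ generate $\B_{11}$. Put $X'=\ol MXM$. Since $Z\prec\ol M(MZ\ol M)M$ for $Z\in\B_{22}$, and $\ol MX^nM\prec X'^n$, the object $X'$ generates $\B_{22}$. By $(i)$, $|X'^n|\leq d(M)^4|(XM\ol M)^n|$. The two corners play symmetric roles, so this settles Morita equivalence.

Now let $\D\subset\C$ have finite index, with $I\prec R$. For some $k$, all simple summands of $XR$ occur in $RY^k$. Then those of $X^n$ occur in $RY^{kn}$, and $(i)$ applies. The opposite inequality is clear.

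$(iii)$ If $\D\subset\C$ has finite index and $A$ is a Q-system in $\D$, then ${}_A\D_A\subset{}_A\C_A$ has finite index, with $A\otimes R\otimes A$ in place of $R$. Finite index and Morita equivalence are both transitive.
\end{proof}

A \emph{grading} of $\C$ by a group $\Gamma$ is a surjection $\deg:\Irr(\C)\to\Gamma$ with $\deg Z=\deg Y\deg Y'$ whenever $Z\prec YY'$. We write $\C_g$ for the component of degree $g$. For a subgroup $\Gamma'$ we write $\C_{\Gamma'}$ for the corresponding subcategory, which has finite index if $\Gamma'$ does. Every grading group is a quotient of the \emph{universal} one, $U(\C)$.

The next lemma adapts an argument of Milnor \cite{Mil}.

\begin{lemma}\label{lem:milnor}
Let $\C$ be finitely generated, with polynomial growth of degree at most $D$, and graded by $\Gamma$. Then $\Gamma$ is finitely generated and virtually nilpotent, of Hirsch length at most $D$. Moreover $\C_{\Gamma'}$ is finitely generated if $\Gamma'$ has finite index or is trivial.
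\end{lemma}

\begin{proof}
The degrees of the summands of a generator $X$ generate $\Gamma$, and the ball of radius $n$ has at most $|X^n|$ elements. The first claim follows from \cite{Gro}, \cite{Bas}.

For a subgroup $\Gamma'$, choose non-zero homogeneous objects $T_s$ whose degrees $s$ represent the right cosets, with $T_e=I$. Inserting $I\prec\ol T_sT_s$ between the letters of a word, we see that $\C_{\Gamma'}$ is generated by the objects $T_s\,x\,\ol T_{s'}$ of degree in $\Gamma'$. Here $x$ runs over a finite self-conjugate set of homogeneous objects generating $\C$. This settles the case of finite index.

Since $\Gamma$ is virtually poly-$\ZZ$, it remains to treat $\Gamma=\ZZ$ and $\Gamma'=0$. Take $0\neq T\in\C_1$. Take a self-conjugate $Z\in\C_0$ which contains $I$, $T\ol T$, $\ol TT$ and generates $\C$ together with $T$ and $\ol T$. For $k\geq0$ put $Z_k=T^kZ\ol T^k$ and $Z_{-k}=\ol T^kZT^k$. By the previous paragraph these objects generate $\C_0$.

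Let $\K_n$ be generated by $Z_0,\dots,Z_n$, and put $W_n=Z_0\cdots Z_n$. Suppose $Z_{n+1}$ has a simple summand $Y\notin\K_n$. Then $W_n$ and $W_nY$ have no common summand, so $|W_{n+1}|\geq2|W_n|$ by Lemma \ref{lem:volume}. As $W_n$ is a word of length $(n+1)^2$, this cannot happen for all $n$. Hence $\K_{n+1}=\K_n$ for some $n$. Then $T\K_n\ol T\subset\K_n$, so $\K_n$ contains every $Z_k$ with $k\geq0$. The same argument applies to $k\leq0$.
\end{proof}

\begin{lemma}\label{lem:fusion}
In the situation of Lemma \ref{lem:milnor}, assume that $\Irr(\C_e)$ is finite. Then $\C$ has a subcategory of finite index of the form $\Hilb_\Lambda^\omega$, with $\Lambda$ finitely generated, torsion-free and nilpotent.
\end{lemma}

\begin{proof}
Each $\C_g$ is an indecomposable left module category over the fusion category $\C_e$, with finitely many simple objects. There are finitely many such module categories up to equivalence \cite[Cor.\ 2.35]{ENO}. If an equivalence $\C_g\to\C_h$ maps a simple $Y$ to $Y'$, then the internal endomorphism algebras $B=Y\ol Y$ and $Y'\ol{Y'}$ are isomorphic. So $\ol Y\otimes_BY'$ is an invertible object of degree $g^{-1}h$.

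Thus the degrees of invertible objects form a subgroup $\Gamma'$ of finite index, and the invertible objects span a subcategory of finite index. Their group is an extension of $\Gamma'$ with finite kernel. It is finitely generated of polynomial growth, so it has a torsion-free nilpotent subgroup $\Lambda$ of finite index.
\end{proof}

\section{Super-extremality defect and entropy}\label{sec:defect}

Fix a generator $X$ of $\C$, and write $\delta=d(X)$, $r=r_X$, $\bar r=\bar r_X$. For $n\geq1$ consider the multi-matrix inclusion and the Jones projection
$$\N_n=1_{\ol X}\otimes\End(X^n)\ \subset\ \M_n=\End(\ol XX^n),\qquad e_n=\delta^{-1}rr^*\otimes1_{X^{n-1}}\in\M_n.$$
The relative commutant carries two states, $\tr$ and $\delta^2\tr(e_n\,\cdot\,)$.

\begin{definition}
Let $g_n\in\N_n'\cap\M_n$ be determined by $\tr(g_ny)=\delta^2\tr(e_ny)$ for $y\in\N_n'\cap\M_n$. We call $\|g_n-1\|_2^2$ the \textbf{defect} of the inclusion.
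\end{definition}

Since $g_n$ is the conditional expectation of $\delta^2e_n$, we have $0\leq g_n\leq\delta^2$ and $\tr(g_n)=1$. For simple $Y$, let $m_n(Y)$ be its multiplicity in $X^n$. Put
$$\nu_n(Y)=\frac{m_n(Y)d(Y)}{\delta^n},\qquad f_n(Y)=\frac{\nu_n(Y)}{d(Y)^2},\qquad H_n=-\sum_Y\nu_n(Y)\log f_n(Y).$$
Then $\nu_n$ is a probability measure and $H_0=0$. Jensen's inequality gives $H_n\leq\log|X^n|$.

\begin{proposition}\label{prop:defect}
We have $\tr(g_n\log g_n)=H_n-H_{n-1}$. If $\C$ has polynomial growth of degree at most $D$, then
$$\liminf_{n\to\infty}\ n\,\|g_n-1\|_2^2\leq2\delta^2D.$$
\end{proposition}

\begin{proof}
An element $y\in\N_n'\cap\M_n$ is a family $y_Y\in\End(\ol XY)$ indexed by the simple $Y\prec X^n$, and $\Tr(y)=\sum_Ym_n(Y)\Tr(y_Y)$. Let $p_Z\in\End(\ol XY)$ be the isotypic projection of the simple object $Z$.

Let $v$ run over an orthonormal basis of isometries $Y\to XZ$. The arrows $w_v=(1_{\ol X}\otimes v^*)(r\otimes1_Z)$ form a basis of $\Hom(Z,\ol XY)$. By sphericality they are mutually orthogonal, with $w_v^*w_v=d(Y)/d(Z)$. Decomposing $X^{n-1}$ into simple objects, we get
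$$\delta\Tr(e_ny)=\sum_{Z,Y}m_{n-1}(Z)\sum_v\Tr(w_v^*y_Yw_v)=\sum_{Z,Y}m_{n-1}(Z)\frac{d(Y)}{d(Z)}\Tr(y_Yp_Z).$$
Hence $g_n$ is central in the relative commutant. Its value on the block $(Y,Z)$ is
\begin{equation}\label{eq:density}
\delta\,\frac{m_{n-1}(Z)d(Y)}{m_n(Y)d(Z)}=\frac{f_{n-1}(Z)}{f_n(Y)}.
\end{equation}
The state $\tr(g_n\,\cdot\,)$ gives this block the mass $\delta^{-n}m_{n-1}(Z)\dim\Hom(Y,XZ)\,d(Y)$. The marginals of these masses are $\nu_{n-1}(Z)$ and $\nu_n(Y)$, and the first claim follows.

On $[0,\delta^2]$ we have $t\log t-t+1\geq(t-1)^2/(2\delta^2)$. So $\|g_n-1\|_2^2\leq2\delta^2(H_n-H_{n-1})$. Finally, $H_n\leq D\log n+O(1)$ forces $\liminf n(H_n-H_{n-1})\leq D$.
\end{proof}

\begin{remark}
If the defect vanishes, (\ref{eq:density}) shows that $\Irr(\C)$ is finite and that $m_n$ is proportional to $d$. The vector of block sizes of $\N_n$ is then a Perron-Frobenius eigenvector, so $\N_n\subset\M_n$ is super-extremal in the sense of \cite{GL}.
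\end{remark}

\section{Central objects and harmonic cocycles}\label{sec:cocycles}

A \emph{central object} is an object $V$ with a half-braiding, that is, natural isomorphisms $\sigma_Y=\sigma^V_Y:YV\to VY$ with $\sigma_{YZ}=(\sigma_Y\otimes1)(1\otimes\sigma_Z)$. An arrow is \emph{central} if it intertwines the half-braidings. The Drinfeld center $\Z(\C)$ is a rigid abelian braided category, in general not semisimple. Its monodromy and twist are
$$M_{V,W}=\sigma^V_W\,\sigma^W_V,\qquad\theta_V=d(V)\psi_V(\sigma^V_V).$$
A central object is \emph{unitary} if its half-braiding is. Unitary central objects are semisimple in $\Z(\C)$. They form a unitarily braided tensor category whose standard solutions are those of $\C$. See \cite{Mue03}, \cite{NY}.

In this section we also need unitary half-braidings on \emph{ind-objects} \cite{NY}. An ind-object $V$ is a family of Hilbert spaces $V(Y)=\Hom(Y,V)$, $Y\in\Irr(\C)$, of arbitrary dimensions. It can be tensored with objects of $\C$. The algebra $\End(V)$ has the semifinite trace $\Tr=\sum_Yd(Y)\Tr_{V(Y)}$, and projections of finite trace correspond to objects of $\C$.

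\begin{definition}
A \textbf{cocycle} with values in $V$ is a natural family $b_Y:Y\to VY$ with
\begin{equation}\label{eq:cocycle}
b_{YZ}=b_Y\otimes1_Z+(\sigma_Y\otimes1_Z)(1_Y\otimes b_Z).
\end{equation}
The \textbf{coboundaries} are the cocycles $(\partial\xi)_Y=\sigma_Y(1_Y\otimes\xi)-\xi\otimes1_Y$ with $\xi\in\Hom(I,V)$, and $H^1(V)$ is the quotient space. A cocycle is \textbf{harmonic} if $\psi_X(b_X)=0$ for the fixed generator $X$.
\end{definition}

Cohomology of this kind was introduced in \cite{PSV}. For $V\in\Z(\C)$, equation (\ref{eq:cocycle}) says that $\left(\begin{smallmatrix}\sigma&b\\0&1\end{smallmatrix}\right)$ is a half-braiding on $E=V\oplus I$. So $H^1(V)$ classifies the extensions
\begin{equation}\label{eq:ext}
0\to V\to E\to I\to0
\end{equation}
in $\Z(\C)$. Let $\V(\C)$ be the set of classes of simple unitary $V\in\Z(\C)$ with $H^1(V)\neq0$.

\begin{theorem}\label{thm:HFD}
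Let $\C$ be finitely generated, with polynomial growth of degree at most $D$. Then
$$\sum_{V\in\V(\C)}d(V)\leq2\delta^2D.$$
In particular $\V(\C)$ is finite. It is non-empty if $\Irr(\C)$ is infinite.
\end{theorem}

Before the proof we need three facts. For an ind-object $V$ with unitary half-braiding, define contractions on $\Hom(I,V)$ by $P_Y\xi=\psi_Y(\sigma_Y(1_Y\otimes\xi))$, and put $P=P_X$. Then
\begin{equation}\label{eq:dirichlet}
\psi_Y((\partial\xi)_Y)=(P_Y-1)\xi,\qquad\|(\partial\xi)_Y\|_2^2=2\,\mathrm{Re}\,\langle\xi,(1-P_Y)\xi\rangle.
\end{equation}
By (\ref{eq:cocycle}), every cocycle satisfies $\|b_Y\|\leq n\|b_X\|$ for $Y\prec X^n$. In particular it is determined by $b_X$.

\begin{lemma}\label{lem:hodge}
A simple unitary $V\in\Z(\C)$ has $H^1(V)\neq0$ if and only if it carries a non-zero harmonic cocycle.
\end{lemma}

\begin{proof}
By (\ref{eq:dirichlet}), a harmonic coboundary is zero, and a fixed vector of $P$ is a central arrow $I\to V$. If $V\not\cong I$, then $P-1$ is therefore invertible, so every cocycle is cohomologous to a harmonic one. If $V=I$, then $b_Y$ is a scalar for simple $Y$ and $b_{\ol Y}=-b_Y$. As $X$ is self-conjugate, $b$ is harmonic.
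\end{proof}

We use the \emph{regular} ind-object $\bigoplus_{Y\in\Irr(\C)}Y\ol Y$. By \cite{NY} it has a unitary half-braiding for which $\Hom(I,\bigoplus Y\ol Y)=\ell^2(\Irr(\C))$ and $d(Y)P_Y$ is the matrix of left multiplication by $Y$. Writing $\xi=hd$, with $d$ the dimension function, we have
\begin{equation}\label{eq:form}
\langle\xi,(1-P)\xi\rangle=\frac1{2\delta}\sum_{Y,Z}\dim\Hom(Z,XY)\,d(Y)d(Z)\,|h(Y)-h(Z)|^2.
\end{equation}

\begin{lemma}\label{lem:exists}
If $\C$ has polynomial growth and $\Irr(\C)$ is infinite, then some ind-object with unitary half-braiding carries a non-zero harmonic cocycle.
\end{lemma}

\begin{proof}
We work in the regular ind-object, where $P$ is self-adjoint. If $h$ is the indicator function of the summands of $X^n$, then $\|\xi\|^2=|X^n|$ and $\langle\xi,P\xi\rangle\geq|X^{n-1}|$. So $1$ lies in the spectrum of $P$. By (\ref{eq:form}) it is not an eigenvalue.

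Choose $\xi_k$ in the spectral subspace of $[1-1/k,1]$ with $\|(\partial\xi_k)_X\|_2=1$. By (\ref{eq:dirichlet}), $\|\psi_X((\partial\xi_k)_X)\|^2\leq1/(2k)$. Now take the ultrapower of each multiplicity space of the regular ind-object. This commutes with tensoring by objects of $\C$, since each multiplicity space of $YV$ or $VY$ is a finite sum of multiplicity spaces of $V$. So the half-braiding passes to the ultrapower. The bounded sequences $((\partial\xi_k)_Y)_k$ define the required cocycle.
\end{proof}

The next inequality is where the defect enters. Let $b$ be a harmonic cocycle with values in an ind-object $V$ with unitary half-braiding. Its covariances are the positive finite rank operators
$$Q_n=\psi_{X^n}(b_{X^n}b_{X^n}^*)\in\End(V).$$
Note that $\Tr(Q_1)=\|b_X\|_2^2$. Let $Q$ be the orthogonal projection of $Q_1$ onto the subspace of central arrows in $L^2(\End(V),\Tr)\subset\End(V)$.

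\begin{proposition}\label{prop:CR}
We have $Q_n/n\to Q$ in $L^2(\End(V),\Tr)$, and
$$\Tr(Q_1)^2\leq\|g_n-1\|_2^2\ \Tr(Q_1Q_n).$$
\end{proposition}

\begin{proof}
Let $\Theta(t)=\psi_X(\sigma_X(1_X\otimes t)\sigma_X^*)$. Then $\Theta=J_1^*J_2$ for the $L^2$-isometries
$$J_1t=\delta^{-1/2}\,t\otimes1_X,\qquad J_2t=\delta^{-1/2}\sigma_X(1_X\otimes t)\sigma_X^*.$$
So $\Theta$ is a contraction. Its fixed vectors are the solutions of $J_1t=J_2t$, that is, the central arrows.

Write (\ref{eq:cocycle}) for $X^n\otimes X$ and apply $\psi_X$. By harmonicity,
$$\psi_X(b_{X^{n+1}})=b_{X^n},\qquad\psi_X(b_{X^{n+1}}b_{X^{n+1}}^*)=b_{X^n}b_{X^n}^*+\sigma_{X^n}(1\otimes Q_1)\sigma_{X^n}^*.$$
Hence $Q_{n+1}=Q_n+\Theta^n(Q_1)$, and the mean ergodic theorem gives the first claim. We also get $\psi_{X^{n-1}}(b_{X^n})=b_X$.

Let $a=(1_V\otimes\bar r^*)(b_X\otimes1_{\ol X}):X\ol X\to V$. Then
$$b_X=(a\otimes1_X)(1_X\otimes r),\qquad aa^*=\delta Q_1,\qquad a\bar r=0.$$
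Put $x=(a^*\otimes1)b_{X^n}\in\Hom(X^n,X\ol XX^n)$. The Frobenius isometry $t\mapsto\hat t=(r^*\otimes1)(1_{\ol X}\otimes t)$ maps this space onto $\M_n$. It sends $\bar r\otimes1_{X^n}$ to $1$, and $1_X\otimes r\otimes1_{X^{n-1}}$ to $\delta e_n$. Therefore
\begin{gather*}
\tr(\hat x)=0,\qquad\|\hat x\|_2^2=\delta^{-1}\Tr(aa^*Q_n)=\Tr(Q_1Q_n),\\
\delta^2\tr(e_n\hat x)=\tr\big((b_X\otimes1)^*b_{X^n}\big)=\Tr(Q_1).
\end{gather*}
Naturality of $b$ gives $\hat x\in\N_n'\cap\M_n$. Thus $\Tr(Q_1)=\tr((g_n-1)\hat x)$, and we conclude by the Cauchy-Schwarz inequality.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:HFD})]
Since $\Tr(Q_1Q)=\Tr(Q^2)$, Propositions \ref{prop:defect} and \ref{prop:CR} give
\begin{equation}\label{eq:key}
\Tr(Q_1)^2\leq2\delta^2D\,\Tr(Q^2)
\end{equation}
for every harmonic cocycle.

Take distinct $V_1,\dots,V_k\in\V(\C)$, with harmonic cocycles $b^i$ normalized by $\|b^i_X\|_2^2=d(V_i)$. For their direct sum, with values in $V=\bigoplus V_i$, we have $Q=1_V$ and $\Tr(Q_1)=d(V)$. So (\ref{eq:key}) gives $d(V)\leq2\delta^2D$.

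If $\Irr(\C)$ is infinite, apply (\ref{eq:key}) to the cocycle $b$ of Lemma \ref{lem:exists}. It shows that $Q\neq0$. The spectral projection $p$ of a non-zero eigenvalue of $Q$ is central and has finite trace. Also $\Tr(pQ_1)=\Tr(pQ)>0$. So $(p\otimes1)b$ is a non-zero harmonic cocycle with values in a unitary object of $\Z(\C)$. By Lemma \ref{lem:hodge}, one of its simple summands lies in $\V(\C)$.
\end{proof}

\section{Cocycles and compact Lie groups}\label{sec:lie}

No growth assumption is needed in this section.

\begin{lemma}\label{lem:transparent}
If $V\in\V(\C)$, then $\theta_V=1$, and $M_{V,W}=1$ for every unitary $W\in\Z(\C)$.
\end{lemma}

\begin{proof}
Take a non-split extension (\ref{eq:ext}). Every central arrow $t$ from $E$ to a unitary central object vanishes on $V$, since otherwise a multiple of $(t|_V)^*t$ would be a retraction onto $V$.

By naturality, $\theta_E-1$ maps $E$ into $V$ and restricts to $\theta_V-1$. So $\theta_V=1$. Likewise $M_{E,W}-1$ maps $EW$ into $VW$ and restricts to $M_{V,W}-1$. The corresponding central arrow $E\to VW\ol W$ vanishes on $V$, so $M_{V,W}=1$.
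\end{proof}

Take finitely many members of $\V(\C)$, and let $\cS\subset\C$ be generated by their underlying objects. For tensor products $W,W'$ of them and their conjugates, $\sigma^{W'}_W=(\sigma^W_{W'})^{-1}$. This arrow is natural in each variable for \emph{all} arrows of $\C$. So it extends to a unitary symmetry of $\cS$ with trivial twist. By the Doplicher-Roberts theorem \cite{DR},
\begin{equation}\label{eq:DR}
\cS\simeq\Rep(L)
\end{equation}
for a compact group $L$, with the symmetry corresponding to the flip. As $\cS$ is finitely generated, $L$ is a Lie group.

For the rest of the section, let $\cS\simeq\Rep(L)$ be any subcategory of $\C$ with $L$ a \emph{connected} compact Lie group. We write $(H_U,\pi_U)$ for the representation given by $U\in\cS$, and $\mathfrak l$ for the complexified Lie algebra of $L$.

\begin{definition}
A central object $W$ is \textbf{adapted} to $\cS$ if its underlying object lies in $\cS$ and $\sigma^W_U$ is the flip for every $U\in\cS$.
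\end{definition}

Tensor products and conjugates of adapted objects are adapted.

We recall the algebras attached to a module category over $\Rep(L)$ \cite{DY}. For $Y,Y'\in\C$ put
$$A(Y,Y')=\bigoplus_{U\in\Irr(\cS)}H_U^*\otimes\Hom(Y,UY').$$
This space is finite-dimensional. For any $U\in\cS$, an arrow $T:Y\to UY'$ and a functional $\varphi\in H_U^*$ define an element $T_\varphi$, by decomposing $U$. Composition and the action of $L$ are given by
$$T'_{\varphi'}T_\varphi=((1_U\otimes T')T)_{\varphi\otimes\varphi'},\qquad l\cdot T_\varphi=T_{\varphi\circ\pi_U(l)^{-1}}.$$
The fixed points are $\Hom(Y,Y')$, and $A_Y=A(Y,Y)$ is a $C^*$-algebra. For $U\in\cS$ we have $A_U=\End(H_U)$, via $T_\varphi\mapsto(\varphi\otimes1)T$.

A connected group acts trivially on the center of $A_Y$. So \emph{$A_Y$ is a full matrix algebra when $Y$ is simple}.

\begin{lemma}\label{lem:adapted}
Let $W$ be adapted to $\cS$.
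\begin{itemize}
\item[$(i)$] If $Y$ is simple and $v\in\Hom(I,W)$, then $\sigma_Y(1_Y\otimes v)=v'\otimes1_Y$ for some $v'\in\Hom(I,W)$.
\item[$(ii)$] Let $b$ be a cocycle with values in $W$, and put $b_Y(\xi)=(b_Y)_\xi\in A_Y$ for $\xi\in H_W^*$. There is an $L$-equivariant linear map $\beta:H_W^*\to\mathfrak l$ such that $b_U(\xi)=\pi_U(\beta(\xi))$ for $U\in\cS$, and
\begin{equation}\label{eq:inner}
b_{Y'}(\xi)\,t-t\,b_Y(\xi)=\beta(\xi)\cdot t,\qquad t\in A(Y,Y').
\end{equation}
\item[$(iii)$] For such a cocycle, the arrow $b_W:W\to WW$ is central.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Let $z=\sigma_Y(1_Y\otimes v)$. For $T:Y\to UY$, naturality of $\sigma$ gives $(1_W\otimes T)z=(\sigma_U\otimes1)(1_U\otimes z)T$. Since $\sigma_U$ is the flip, this reads $T_\varphi z_\xi=z_\xi T_\varphi$. So every $z_\xi$ is a scalar, which is the claim.

$(ii)$ The operators $b_U(\xi)\in\End(H_U)$ are natural in $U$, and by (\ref{eq:cocycle}) they satisfy the Leibniz rule on tensor products. By Tannaka duality they come from a unique element $\beta(\xi)\in\mathfrak l$. The map $\beta$ is equivariant because each $b_U$ is an intertwiner. For $T:Y\to UY'$, naturality of $b$ gives
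$$(1_W\otimes T)b_Y=(b_U\otimes1)T+(\sigma_U\otimes1)(1_U\otimes b_{Y'})T.$$
Pairing with $\xi\otimes\varphi$ yields $T_\varphi b_Y(\xi)=-\beta(\xi)\cdot T_\varphi+b_{Y'}(\xi)T_\varphi$.

$(iii)$ Let $E=W\oplus I$ be the extension defined by $b$. The central arrow $M_{E,W}-1$ vanishes on $WW$. The arrow it induces on the quotient $W$ is $b_W$.
\end{proof}

\begin{proposition}\label{prop:lie}
Let $V\in\V(\C)$. Assume that the group $L$ in (\ref{eq:DR}), formed with $V$ alone, is connected and non-trivial. Then $L$ has trivial center, $\dim H^1(V)=1$, and $\beta$ is an isomorphism for every non-zero cocycle.
\end{proposition}

\begin{proof}
The object $V$ is adapted and $\pi_V$ is faithful. By Lemma \ref{lem:adapted} $(i)$, the $L$-invariant part of $V$ is a central subobject. As $V$ is simple and $L\neq1$, we get $\Hom(I,V)=0$.

Let $b\neq0$ be a cocycle. If $\beta=0$, then by (\ref{eq:inner}) each $b_Y(\xi)$ is a scalar for simple $Y$. Then $b_Y\in\Hom(I,V)\otimes1_Y=0$, a contradiction. So $\beta\neq0$, and hence $b_V\neq0$. The arrow $V\ol V\to V$ corresponding to $b_V$ is central and non-zero, so it is surjective. This means that $\xi\mapsto b_V(\xi)$ is injective. So $\beta$ is injective.

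The range of $\beta$ is an ideal of $\mathfrak l$ without invariant vectors, hence semisimple. The connected group $L$ acts faithfully on it. So $L$ is its adjoint group and $\beta$ is onto.

Finally, let $b'$ be another cocycle, with map $\beta'$. For some $\lambda\in\CC$ the map $\beta'-\lambda\beta$ is not injective. Hence $b'=\lambda b$.
\end{proof}

\begin{proposition}\label{prop:split}
Assume that $L$ has trivial center. Let $V$ be an adapted unitary central object, with a cocycle $b$ for which $\beta$ is an isomorphism. Then, after passing twice to the neutral component of a grading by a finite group, $\C$ becomes unitarily equivalent to $\Rep(L)\boxtimes\D$ for a subcategory $\D$.
\end{proposition}

\begin{proof}
Identify $H_V^*$ with $\mathfrak l$ through $\beta$. Then $V$ generates $\cS$, and $b_V$ is, up to sign, the transpose of the Lie bracket.

We first make $\cS$ central. Let $Y$ be simple and $T\in\Hom(V^j,V^k)$. By Lemma \ref{lem:adapted} $(i)$, applied to $V^k\ol{V^j}$, there is $\alpha_Y(T)\in\Hom(V^j,V^k)$ with
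$$\sigma^{V^k}_Y(1_Y\otimes T)=(\alpha_Y(T)\otimes1_Y)\,\sigma_Y^{V^j}.$$
The map $\alpha_Y$ preserves composition, adjoints and tensor products. It fixes central arrows, in particular the flips and $b_V$. Also $\alpha_Z=\alpha_Y\alpha_{Y'}$ for $Z\prec YY'$.

The symmetric fiber functor on $\Rep(L)$ is unique up to isomorphism \cite{DR}. So $\alpha_Y$ is conjugation by the tensor powers of an invertible operator on $H_V$. This operator fixes $b_V$, so it comes from an automorphism of $\mathfrak l$. Inner automorphisms fix every $T$, and $\mathfrak l$ has a finite outer automorphism group. Thus $Y\mapsto\alpha_Y$ is a grading by a finite group. We replace $\C$ by its neutral component, which contains $\cS$. The half-braidings of the powers of $V$ then define a braided functor $\cS\to\Z(\C)$.

The spaces $A(Y,Y')$ are now the arrow spaces of a monoidal category, the de-equivariantization of $\C$ (cf.\ \cite{Mue00}). For $T:Y\to UY'$ and $T':Z\to U'Z'$ the product is
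$$T_\varphi\otimes T'_{\varphi'}=\big((1_U\otimes\sigma^{U'}_{Y'}\otimes1_{Z'})(T\otimes T')\big)_{\varphi\otimes\varphi'}.$$
Equation (\ref{eq:cocycle}) becomes $b_{YZ}(\xi)=b_Y(\xi)\otimes1+1\otimes b_Z(\xi)$. By (\ref{eq:inner}) and equivariance, $[b_Y(\xi),b_Y(\eta)]=b_Y([\xi,\eta])$. So $b_Y$ integrates to a homomorphism $u_Y$ from the compact universal cover $\tilde L$ into the invertible elements of $A_Y$, with
$$u_{YZ}=u_Y\otimes u_Z,\qquad u_{Y'}(l)\,t\,u_Y(l)^{-1}=l\cdot t\quad(t\in A(Y,Y')).$$
For $z$ in the finite center of $\tilde L$, the element $u_Y(z)$ is $L$-invariant, so it lies in $\End(Y)$. It is natural and multiplicative in $Y$. This gives a second grading by a finite group. We pass again to the neutral component, where each $u_Y$ is a representation of $L$.

Let $\D$ consist of the objects with $b_Y=0$. It is closed under sums, subobjects and tensor products. It is closed under conjugates too: if $b_Y=0$, then $0=b_{Y\ol Y}\bar r_Y=(\sigma_Y\otimes1)(1\otimes b_{\ol Y})\bar r_Y$. The half-braidings make $U\boxtimes Y\mapsto UY$ a unitary tensor functor $\cS\boxtimes\D\to\C$.

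For $Y,Y'\in\D$, the group $L$ acts trivially on $A(Y,Y')$ by (\ref{eq:inner}). So $\Hom(Y,UY')=0$ for every non-trivial simple $U\in\cS$, and the functor is fully faithful.

Finally let $Y\in\C$ be simple. Then $A_Y\cong\End(H_U)$ and $u_Y\cong\pi_U$ for some $U\in\cS$. The idempotent $\int_Lu_{\ol UY}(l)\,dl$ lies in $\End(\ol UY)$. It is non-zero, because the matrix algebra $A_{\ol U}\otimes A_Y$ embeds unitally in $A_{\ol UY}$. Its range $Y_0$ lies in $\D$, and $Y\prec UY_0$. So the functor is an equivalence.
\end{proof}

\section{Structure of categories of polynomial growth}\label{sec:proof}

We need to transport central objects, both along Morita equivalences and along the components of a grading. The two cases are covered by one statement on 2-$C^*$-categories.

Let $\B$ be a rigid 2-$C^*$-category with simple units and with all $\B_{ij}\neq0$. A central object of $\B$ is a family $E_i\in\B_{ii}$ with natural multiplicative isomorphisms $\sigma_Y:YE_j\to E_iY$ for $Y\in\B_{ij}$.

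\begin{proposition}[Schauenburg \cite{Sch}, Neshveyev and Yamashita \cite{NY}]\label{prop:morita}
For every $i$, restriction is a tensor equivalence $\Z(\B)\to\Z(\B_{ii})$. Unitary central objects have unitary extensions. If $\B_{jj}$ is the category of bimodules over a Q-system $A\in\B_{ii}$, then $E_j=E_i\otimes A$, with the left action of $A$ defined through $\sigma_A$.
\end{proposition}

The references treat bimodules over an algebra, which covers the case of finitely many objects. The general case follows because extensions are unique up to a unique isomorphism.

\begin{proof}[Proof (of Theorem \ref{thm:main})]
Assume $(b)$. Volume is multiplicative on Deligne products. It grows like $n^{D(\Gamma)}$ in $\Hilb_\Gamma^\omega$ \cite{Bas}, and like $n^{\dim G}$ in $\Rep(G)$ by Weyl's dimension formula \cite{BV}. Lemma \ref{lem:volume} gives $(a)$ and the growth estimate.

Assume $(a)$. We argue by induction on an integer bound $D$ for the degree. If $D=0$, then $\Irr(\C)$ is finite and $(b)$ holds with trivial groups.

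\emph{Reduction to a connected group.} By Lemmas \ref{lem:volume} and \ref{lem:milnor}, we may choose $\C$ in its Morita class so that the Hirsch length of $\Gamma_0=U(\C)$ is maximal. The neutral component $\C_e$ is finitely generated of polynomial growth. So $\V(\C_e)$ is finite by Theorem \ref{thm:HFD}, and it generates a subcategory $\Rep(L)\subset\C_e$ as in (\ref{eq:DR}).

Let $L^0$ be the identity component, and let $A\in\Rep(L)$ be the commutative Q-system of functions on $L/L^0$. The category ${}_A\C_A$ is again graded by $\Gamma_0$, with neutral component ${}_A(\C_e)_A$. By Proposition \ref{prop:morita}, the set $\V$ of this component consists of the objects $V\otimes A$ with $V\in\V(\C_e)$. As $\sigma_A^V$ is the flip, they lie in the subcategory of $A$-modules in $\Rep(L)$, which is $\Rep(L^0)$. This subcategory has no non-trivial fusion subcategories.

After replacing $\C$ by ${}_A\C_A$, we therefore have a grading by $\Gamma_0$ with two properties:
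\begin{itemize}
\item the group $L$ defined by $\V(\C_e)$ is connected;
\item the kernel $K$ of $U(\C)\to\Gamma_0$ is finite, by maximality of the Hirsch length.
\end{itemize}
If $\Irr(\C_e)$ is finite, we conclude by Lemma \ref{lem:fusion}. So assume it is infinite. Then $\V(\C_e)\neq\emptyset$.

\emph{The action of $\Gamma_0$.} Let $\B$ have object set $\Gamma_0$ and $\B_{g,h}=\C_{gh^{-1}}$. Every $E\in\Z(\C_e)$ extends to a family $(E_g)_g$ with $E_e=E$. The translated family $(E_{gh})_g$ extends $E_h$. So $E\mapsto E_g$ is an action of $\Gamma_0$ on isomorphism classes. It is given by tensor equivalences preserving unitarity, so it permutes the finite set $\V(\C_e)$.

\emph{The group $L$ is non-trivial.} Suppose $L=1$, and take a non-split extension $E$ of $I$ by a member of $\V(\C_e)$. The underlying object of each $E_g$ is then a multiple of $I$, which we regard as a vector space. For simple $Y\in\C_g$, the arrow $\sigma_Y:YE_h\to E_{gh}Y$ is a linear isomorphism $E_h\to E_{gh}$. By naturality and multiplicativity, these maps define a representation of $U(\C)$ on $\bigoplus_hE_h$.

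The finite group $K$ preserves $E_e$, and its action there gives the half-braiding of $E$ on $\C_e$. Averaging over $K$ produces a central splitting $I\to E$. This is a contradiction.

\emph{Extension of the cocycle.} Thus some $V\in\V(\C_e)$ generates a subcategory $\cS\simeq\Rep(G_1)$, where $G_1$ is a non-trivial quotient of $L$. Proposition \ref{prop:lie} applies to $V$ in $\C_e$. Let $E$ be the extension given by a non-zero cocycle $b$, and let $\Gamma'\subset\Gamma_0$ be the stabilizer of $V$. It has finite index.

For $g\in\Gamma'$, the object $E_g$ is a non-split extension of $I$ by $V_g\cong V$. Since $\dim H^1(V)=1$, there is an isomorphism $E_g\to E$ in $\Z(\C_e)$ compatible with the maps to $I$. It is unique, because every central arrow $E\to V$ is zero. Use it to identify $E_g$ with $E$.

The family $(E_g)_{g\in\Gamma'}$ and its translate by any $h\in\Gamma'$ now have the same restriction at $e$. By Proposition \ref{prop:morita} they are isomorphic, compatibly with the maps to $I$. By uniqueness, every component of this isomorphism is the identity. Hence $\sigma_Y:YE_h\to E_{gh}Y$ does not depend on $h\in\Gamma'$. So the extension (\ref{eq:ext}) lives in $\Z(\C_{\Gamma'})$, and both $\sigma^V$ and $b$ extend to $\C_{\Gamma'}$.

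The extended half-braiding of $V$ is unitary. Indeed the isomorphism $V_g\to V$ between simple unitary central objects is $\lambda_g$ times a unitary, for some $\lambda_g>0$. The same then holds for $\sigma^V_Y$ with $Y\in\C_g$. The non-zero arrow $b_V:V\to VV$ is central by Lemma \ref{lem:adapted} $(iii)$. Comparing norms gives $\lambda_g=\lambda_g^2$, so $\lambda_g=1$.

\emph{Conclusion.} Proposition \ref{prop:split}, applied to $\C_{\Gamma'}$, gives a subcategory $\Rep(G_1)\boxtimes\D$ of finite index in $\C$. It is finitely generated by Lemma \ref{lem:milnor}, hence so is $\D$. Volume grows at least linearly in $\Rep(G_1)$, so $\D$ has growth of degree at most $D-1$.

By induction, $\D$ is virtually $\Rep(G_2)\boxtimes\Hilb_\Gamma^\omega$. By Lemma \ref{lem:volume} $(iii)$, $\C$ is virtually $\Rep(G_1\times G_2)\boxtimes\Hilb_\Gamma^\omega$.
\end{proof}

\section{Minimal index and return probabilities}\label{sec:cons}

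We say that a finite index subfactor $N\subset M$ has polynomial growth if the tensor category generated by ${}_NL^2(M)_N$ does. This is the growth of the principal graph, each even vertex being counted with its squared dimension. The dimension of ${}_NL^2(M)_N$ is the minimal index.

\begin{corollary}\label{cor:index}
In a finitely generated tensor category of polynomial growth, all dimensions are algebraic integers. In particular, the minimal index of a subfactor of polynomial growth is an algebraic integer.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, we have $\C=\B_{11}$, where $\B_{22}$ has a subcategory $\D$ of finite index with integer dimensions. There are simple $M_1,\dots,M_k\in\B_{12}$ such that every simple 1-arrow in $\B_{12}$ is contained in some $M_iY$ with $Y\in\D$.

The largest subobject $B_i$ of $\ol M_iM_i$ lying in $\D$ is a Q-system with $\Hom(I,B_i)=\CC$. We have $M_iY=M_i\otimes_{B_i}B_iY$ and $\End(M_iY)=\End_{B_i}(B_iY)$. So every summand of $M_iY$ has the form $M_i\otimes_{B_i}N$ for a $B_i$-module $N$ in $\D$. Its dimension is $d(N)d(M_i)/d(B_i)$.

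Thus the dimensions of the 1-arrows in $\B_{12}$ generate a non-zero subgroup of $\sum_i\ZZ\,d(M_i)/d(B_i)$. This finitely generated group is stable under multiplication by $d(X)$ for each $X\in\C$.
\end{proof}

\begin{corollary}\label{cor:BV}
Let $X\neq0$ be a self-conjugate object such that $I\oplus X$ generates $\C$. Put
$$v(n)=|(I\oplus X)^n|,\qquad p_n=\frac{\dim\Hom(I,X^{2n})}{d(X)^{2n}}.$$
For real $D\geq0$, we have $v(n)\asymp n^D$ if and only if $p_n\asymp n^{-D/2}$. In this case $D$ is an integer.
\end{corollary}

\begin{remark}
Let $\mathbb G$ be a compact matrix quantum group of Kac type with fundamental representation $u$. Take $\C=\Rep(\mathbb G)$ and $X=u\oplus\bar u$. Intrinsic and ordinary dimensions agree, so the corollary answers the question of \cite{BV} for $\mathbb G$.

Moreover $v(n)$ is the dimension of the space of polynomials of degree at most $n$ in the coefficients of $X$. So Theorem \ref{thm:main} characterizes the $\mathbb G$ of Kac type whose Hopf $*$-algebra has finite Gelfand-Kirillov dimension, and it shows that this dimension is an integer.
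\end{remark}

\begin{proof}[Proof (of Corollary \ref{cor:BV})]
We adapt the usual spectral estimates for random walks on groups. Work in the regular ind-object, with $P=P_X$ and $\delta=d(X)$. Let $\varepsilon\in\ell^2(\Irr(\C))$ be the basis vector of $I$. It is a trace vector for the operators $P_Y$.

Let $\mu$ be the spectral measure of $P$ at $\varepsilon$. Let $q_t$ be the spectral projection of $[1-t,1]$, and put $F(t)=\|q_t\varepsilon\|^2$. The odd moments of $\mu$ are non-negative, so
\begin{equation}\label{eq:moments}
\int_{[0,1]}x^{2n}\,d\mu\leq p_n\leq2\int_{[0,1]}x^{2n-1}\,d\mu.
\end{equation}

Take $t=1/(2\delta n^2)$ and $\xi=q_t\varepsilon$. For simple $Y\prec(I\oplus X)^n$,
$$\|(\partial\xi)_Y\|_2^2\leq n^2\|(\partial\xi)_X\|^2\leq n^2\delta\,\|(\partial\xi)_X\|_2^2\leq F(t).$$
The trace property and (\ref{eq:dirichlet}) give $\xi(Y)/d(Y)=\langle\xi,P_Y\xi\rangle\geq F(t)/2$. Summing squares, $F(t)\geq F(t)^2v(n)/4$. That is,
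\begin{equation}\label{eq:upper}
F\big(1/(2\delta n^2)\big)\leq4/v(n).
\end{equation}

Suppose $v(n)\asymp n^D$, so that $v(2n)\leq Cv(n)$ for some $C$. Let $\ell(Y)$ be the least $k$ with $Y\prec X^k$, and put $\eta(Y)=d(Y)\max(2n-\ell(Y),0)$. Then $\|\eta\|^2\geq n^2v(n)$, and $\langle\eta,(1-P)\eta\rangle\leq v(2n)/2$ by (\ref{eq:form}). Hence $\|q_t\eta\|^2\geq\|\eta\|^2/2$ for $t=C/n^2$.

Now $\eta=R\varepsilon$, where $R$ is right multiplication by $\sum_Y\eta(Y)Y$. This operator commutes with $P$, and $\|R\|\leq2n\,v(2n)$. Therefore
$$F(C/n^2)\geq\frac1{8C^2v(n)}.$$
Together with (\ref{eq:upper}), this gives $F(t)\asymp t^{D/2}$ as $t\to0$. So $p_n\asymp n^{-D/2}$ by (\ref{eq:moments}).

Conversely, suppose $p_n\asymp n^{-D/2}$. By (\ref{eq:moments}), $p_n\leq2F(t)+2(1-t)^{2n-1}$. Taking $t=n^{-1/2}$ shows that $F(t)\geq c\,t^D$ for small $t$. Then $v(n)=O(n^{2D})$ by (\ref{eq:upper}). By Theorem \ref{thm:main}, $v(n)\asymp n^{D'}$ for an integer $D'$. The first part gives $D'=D$.
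\end{proof}

\end{document}
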